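\documentclass[twoside]{amsart}
\usepackage{latexsym,amssymb}

\def\demo{\noindent{\bf Proof. }}
\def\Box{\hfill\hbox{}\nobreak\vrule width 1.6mm height 1.6mm depth 0mm\par\goodbreak\smallskip}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\O{{\mathcal O}}
\def\Sym{{\rm Sym}}
\def\Tor{{\rm Tor}}
\def\Ext{{\rm Ext}}
\def\depth{{\rm depth}\,}
\def\rank{{\rm rank}\,}
\def\e{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth Varieties of Large Depth are Complete Intersections]
{Smooth Projective Varieties of Large Depth\\ are Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Mathematics Subject Classification}. Primary 14M07, 13C40; Secondary 13C15, 14F17.}

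\begin{abstract}
We prove that a smooth complex projective variety of codimension $g$ and dimension at least $10^4g^6$ is a complete intersection if its homogeneous coordinate ring has depth at least $16g^4$. This gives an analogue in every codimension of a theorem of Evans and Griffith in codimension two. It also proves Hartshorne's conjecture for arithmetically Cohen--Macaulay varieties, with a polynomial bound in place of the conjectured linear one.
\end{abstract}

\maketitle

\section{Introduction}

Hartshorne's conjecture (\cite{H}) predicts that a smooth variety $X\subset\PP^n$ of codimension $g$ is a complete intersection as soon as $\dim X>2g$. In this paper we prove that, over $\CC$, it is a complete intersection if $\dim X\geq 10^4g^6$ and
$$
H^q(\PP^n,{\mathcal I}_X(t))=0\qquad\text{for } 1\leq q<16g^4 \text{ and all } t .
$$
The second condition says that the homogeneous coordinate ring has depth at least $16g^4$. Nothing is assumed about the degree of $X$, its canonical bundle, or the number and degrees of its equations. Moreover, the number of cohomology modules that are required to vanish does not grow with $n$. In particular, the result applies to every smooth arithmetically Cohen--Macaulay variety of dimension at least $10^4g^6$.

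The earlier results closest to ours are of two kinds:

\begin{itemize}
\item[a)] An ideal of height $g$ in a regular local ring that needs $m>g$ generators already fails to be a complete intersection in codimension at most $m+2g-1$ (Huneke, \cite{Hu}, improving on Faltings, \cite{F}).

\item[b)] A smooth projectively normal variety of codimension two in $\PP^n$, $n\geq 6$, is a complete intersection (Evans--Griffith, \cite{EG}).
\end{itemize}

\noindent
Statement a) holds in every codimension but depends on the number of equations. Likewise, the criteria of \cite{R}, \cite{BEL}, \cite{IR} and \cite{ESS} depend on the degree of $X$ or of its equations. Statement b) has no such dependence, but it rests on Serre's construction, which is special to codimension two. Arithmetically Cohen--Macaulay varieties of codimension three can be treated with the structure theorem of \cite{BE}. We know of no published result like b) for $g\geq4$.

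Our starting point is the work of Eisenbud, Huneke and Ulrich on the generalized principal ideal theorem of \cite{EE} and \cite{Br}. In \cite{EHU1} they bound the heights of order ideals and Fitting ideals. In \cite{EHU2} they recover and extend a) in this way, and they name Hartshorne's conjecture as the main open problem of the subject. Our proof also turns on an order ideal, that of an equation $f$ of least degree in the conormal module. If $f$ vanishes somewhere as a section of the twisted conormal bundle, then it does so in codimension at most $g$. We show that this is incompatible with $f$ being a minimal generator, and then repeat the argument modulo $f$.

This is the strategy of the syzygy theorem of Evans and Griffith; see also Ein's proof by vanishing theorems (\cite{Ein}). The new difficulty is a series of obstructions in the cohomology of exterior powers of the conormal bundle, and most of the paper is devoted to removing them. In Section 2 we show that the least slope of a nef bundle of small rank almost bounds its slopes on all subvarieties of moderate dimension. The use of Chern roots and Segre classes for such bundles goes back to Schneider (see \cite{HS}). In Section 3 we convert this numerical statement into a vanishing theorem, using the solution of generalized Monge--Amp\`ere equations by Datar and Pingali (\cite{DP}), which builds on work of Chen (\cite{C}). Section 4 shows how to factor out the equations already found, and Section 5 contains the main theorem.

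We do not prove Hartshorne's conjecture itself. The hypothesis on depth remains, and our bounds are far from linear. We have not tried to optimize the constants.

All varieties are irreducible and defined over $\CC$. The hyperplane class and its pull-backs are written $H$. For a vector bundle $E$, the tautological class on the bundle $\PP(E)$ of one-dimensional quotients is written $\xi$. The slope of a torsion free sheaf $G$ on a $k$-dimensional variety is $c_1(G)H^{k-1}/(\rank G\cdot H^k)$. See \cite{L} for positivity and the classical vanishing theorems, and \cite{HL} for Harder--Narasimhan filtrations.

\section{Chern Roots and Slopes}

\begin{Lemma}\label{rec}
Let $a_1,\dots,a_\ell$ be complex numbers of modulus at least $\lambda>0$, and let $w\geq1$. If $t_0,\dots,t_{w+\ell-1}$ satisfy the linear recurrence with characteristic polynomial $\prod(z-a_i)$, then
$$
|t_0|\leq (2w)^\ell\max_{w\leq i<w+\ell}|t_i|\lambda^{-i}.
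$$
\end{Lemma}

\demo
Set $f=\prod(1-z/a_i)$, and let $h$ be the sum of the terms of degree $<w$ in the power series $1/f$. Then $1-fh=\sum_{w\leq i<w+\ell}\rho_iz^i$, and
$$
\sum|\rho_i|\lambda^i\leq 2^\ell\binom{w+\ell-1}{\ell}\leq(2w)^\ell.
$$
The linear functional $z^i\mapsto t_i$ annihilates $fh$, so $t_0=\sum\rho_it_i$.
\Box

\medskip

In the rest of this section $X\subset\PP^n$ is a smooth variety of dimension $k\geq 2001g^5$, and $E$ is a nef vector bundle on $X$ of rank $r\leq g$. We assume that $c_i(E)=c_iH^i$ in rational cohomology, for some $c_i\in\QQ$, and write
$$
p(z)=\sum(-1)^ic_iz^i=\prod_{i=1}^r(1-a_iz),\qquad |a_1|\leq\dots\leq|a_r|.
$$
Let $\mu_1\leq\dots\leq\mu_r$ be the Harder--Narasimhan slopes of $E$, each repeated according to the rank of its factor. We assume that $\mu_1>0$.

\begin{Theorem}\label{slope}
Set $d=101g^4$. Every $d$-dimensional subvariety $Y\subset\PP(E)$ satisfies
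$$
\xi\cdot H^{d-1}\cdot Y\ \geq\ \Big(1-\frac1{4g^2}\Big)\mu_1\,H^d\cdot Y.
$$
\end{Theorem}

The proof requires a comparison of the roots $a_i$ with the slopes $\mu_i$.

\begin{Lemma}\label{roots}
Set $\e=1/(24g^3)$, and suppose that $s=r$ or $\mu_s<\mu_{s+1}$. At least $s$ of the $a_i$ have modulus less than $(1+\e)\mu_s$. If exactly $s$ of them do, then
$$
\Big|\sum_{i\leq s}a_i-\sum_{i\leq s}\mu_i\Big|\leq\e\mu_s .
$$
\end{Lemma}

\noindent{\bf Proof of Lemma~\ref{roots}.}
Consider the Harder--Narasimhan quotient of $E$ with slopes $\mu_1,\dots,\mu_s$. On a smooth birational model $X'$ of $X$ it becomes a locally free quotient $Q$ of the pull-back of $E$, and $Q$ is nef. For $0\leq j\leq k$ let $v_j$ be the intersection number $\xi^{s-1+j}H^{k-j}$ on $\PP(Q)$, divided by $\deg X$. Thus $v_0=1$ and $v_1=\mu_1+\dots+\mu_s$. We first prove an estimate of Le Potier--Simpson type:
\begin{equation}\label{segre}
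0\leq v_j\leq\binom{j+s-1}{j}\mu_s^j\leq (j+1)^g\mu_s^j .
\end{equation}

Cut $X'$ successively by general members of $|aH|$, with $a\gg0$. This gives $X'=X_k\supset\dots\supset X_0$, where $X_0$ consists of $a^k\deg X$ points. By the Mehta--Ramanathan theorem, the Harder--Narasimhan filtration restricts to that of $Q$ on the curve $X_1$. Since the characteristic is zero, $(\Sym^NQ)(-t)$ has no nonzero sections on $X_1$ for $t>N\mu_s$. Filtering sections on $X_j$ by their orders of vanishing along $X_{j-1},\dots,X_0$, we find
$$
h^0(X_j,\Sym^NQ)\leq\binom{\lfloor N\mu_s/a\rfloor+j}{j}\binom{N+s-1}{s-1}a^k\deg X .
$$
As $Q$ is nef, the left side is
$$
v_j\,a^{k-j}\deg X\,\frac{N^{s-1+j}}{(s-1+j)!}+O(N^{s-2+j}).
$$
Letting $N\to\infty$ gives (\ref{segre}).

The $v_j$ are the Segre numbers of $Q$, and the kernel of $E\to Q$ has rank $r-s$. By the Whitney formula, the coefficient of $z^j$ in $p(z)\sum v_iz^i$ is therefore zero for $r-s<j\leq k$. Set $\lambda=(1+\e)\mu_s$ and write $p=p'p''$, where $p'$ collects the factors with $|a_i|<\lambda$ and $p''$ collects the remaining $\ell$ factors. Define $t_j$ by $\sum t_jz^j=p'(z)\sum v_iz^i$. Then (\ref{segre}) gives
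$$
|t_j|\leq3^g(j+1)^g\mu_s^j\qquad(j\leq k).
$$
Put $w=2000g^5$, so that $w+g\leq k$. We have
$$
\big(6w(w+g+1)\big)^g(1+\e)^{-w}\leq\e,
$$
because $g\log(12w^2)+\log(1/\e)\leq21g^2\leq w\e/2$.

If $\ell>r-s$, then $t_0,\dots,t_k$ satisfy the recurrence belonging to the roots $a_i$ that occur in $p''$. Lemma~\ref{rec} gives $1=|t_0|\leq\e$, which is absurd. This proves the first assertion. If $\ell=r-s$, then $t_1,\dots,t_k$ satisfy that recurrence, and Lemma~\ref{rec} gives $|t_1|\leq\e\mu_s$. (For $\ell=0$ we simply have $t_1=0$.) Since $t_1=v_1-\sum_{i\leq s}a_i$, the second assertion follows.
\Box

\medskip

\noindent{\bf Proof of Theorem~\ref{slope}.}
Set $\eta=1/(8g^2)=3g\e$. By Lemma~\ref{roots} we have $|a_i|<(1+\e)\mu_i$ for all $i$. We show by descending induction on $i$ that
$$
|a_i|\geq(1-\eta)\mu_i .
$$
Let $s\geq i$ be the least index such that $s=r$ or $\mu_{s+1}>(1+3\eta)\mu_s$. Then $\mu_s\leq(1+3\eta)^g\mu_i\leq3\mu_i$. If $s<r$, the induction hypothesis gives
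$$
|a_{s+1}|\geq(1-\eta)(1+3\eta)\mu_s\geq(1+\e)\mu_s.
$$
So in either case the second part of Lemma~\ref{roots} applies, and
$$
|a_i|\ \geq\ \sum_{l\leq s}\mu_l-\e\mu_s-\sum_{l\leq s,\ l\neq i}(1+\e)\mu_l\ \geq\ \mu_i-s\e\mu_s\ \geq\ (1-\eta)\mu_i .
$$

Now set $x_i=\xi^iH^{d-i}\cdot Y\geq0$. We may assume that $x_0>0$. The relation $\sum(-1)^ic_iH^i\xi^{r-i}=0$ shows that $x_0,\dots,x_d$ satisfy the recurrence with characteristic polynomial $\prod(z-a_i)$. Since $\xi$ and $H$ are nef, the Khovanskii--Teissier inequalities (\cite[Section 1.6]{L}) give $x_i\leq(x_1/x_0)^ix_0$. If $x_1/x_0\leq(1-\eta)|a_1|$, then Lemma~\ref{rec} with $w=100g^4$ yields
$$
1\leq(2w)^g(1-\eta)^w\leq\exp\big(g\log(200g^4)-12g^2\big)<1.
$$
Hence $x_1/x_0>(1-\eta)^2\mu_1\geq(1-2\eta)\mu_1$.
\Box

\section{A Vanishing Theorem}

We use the following case of the main theorem of \cite{DP}. Let $T$ be a smooth projective variety of dimension $m$, let $A$ and $B$ be ample $\QQ$-divisors, and let $\beta$ be a K\"ahler form in the class of $B$. Let $c_0,\dots,c_{m-1}$ be positive constants with $A^m=\sum_ic_iA^iB^{m-i}$. Suppose that every subvariety $Y$ of codimension $c$, $0<c<m$, satisfies
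\begin{equation}\label{DP}
\Big(\binom mc A^{m-c}-\sum_{i=c}^{m-1}c_i\binom ic A^{i-c}B^{m-i}\Big)\cdot Y>0 .
\end{equation}
Then the class of $A$ contains a K\"ahler form $\alpha$ with $\alpha^m=\sum_ic_i\,\alpha^i\wedge\beta^{m-i}$.

\begin{Proposition}\label{AN}
Let $A$ and $B$ be ample $\QQ$-divisors on a smooth projective variety $T$ of dimension $m$. Let $K>1$ be such that
$$
(A+B)^{\dim Y}\cdot Y<K\,A^{\dim Y}\cdot Y
$$
for every subvariety $Y\subseteq T$ of positive dimension. If $L$ is a line bundle with $c_1(L)=A-B$, then
$$
H^q(T,\Omega^p_T\otimes L^{-1})=0\qquad\text{for }\ p+q<m(2K^{-1/m}-1).
$$
\end{Proposition}

\demo
Take $c_i=\binom mi/(K-1)$ for $0<i<m$, and define $c_0$ by the equation $A^m=\sum c_iA^iB^{m-i}$. The hypothesis for $Y=T$ gives $c_0>1/(K-1)$. The left side of (\ref{DP}) equals
$$
\frac{1}{K-1}\binom mc\big(KA^{m-c}-(A+B)^{m-c}\big)\cdot Y,
$$
which is positive. We thus obtain K\"ahler forms $\alpha,\beta$ with $K\alpha^m\geq(\alpha+\beta)^m$.

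At each point, the eigenvalues $x_1,\dots,x_m$ of $\alpha$ with respect to $\omega=\alpha+\beta$ lie between $0$ and $1$, and their product is at least $1/K$. Choose a metric on $L$ with curvature form $\alpha-\beta$. The eigenvalues $\gamma_i=2x_i-1$ of this form are less than $1$. By the inequality of the arithmetic and geometric means,
$$
\sum\gamma_i\geq m(2K^{-1/m}-1).
$$
On $(p,q)$-forms with values in $L^{-1}$, the curvature term of the Bochner--Kodaira--Nakano identity for $\omega$ has eigenvalues
$$
\sum_{i=1}^m\gamma_i-\sum_{i\in I}\gamma_i-\sum_{i\in J}\gamma_i,\qquad |I|=p,\ |J|=q
$$
(\cite[Chapter VII]{D}). These are positive in the stated range, so there are no nonzero harmonic forms.
\Box

\medskip

We have to work on zero loci of sections, which may be singular. Call a resolution of singularities $W\to Z$ of a projective variety {\it admissible\/} if $W$ carries an effective divisor $D$, possibly zero, with simple normal crossing support and with $-D$ ample over $Z$. Admissible resolutions exist by Hironaka's theorem, and the identity map of a smooth variety is one. We omit pull-backs to $W$ from the notation.

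Part a) of the next theorem is a form of Le Potier's vanishing theorem (\cite{LP}; see \cite{EL} for tensor products). The point is part b), which allows positive twists.

\begin{Theorem}\label{van}
Let $Z\subset\PP^n$ be a variety of dimension $m$ with an admissible resolution $W$, and let $E$ be a nef vector bundle of rank $r$ on $Z$. Let $b\geq1$ and set $e=b(r-1)$. Then $H^q(W,(E^*)^{\otimes b}(t))=0$ in each of the following cases.
\begin{itemize}
\item[a)] $t<0$ and $q<m-e$.
\item[b)] There are an integer $d\geq1$ and rational numbers $\theta>0$ and $0<\e\leq1$ such that $\xi H^{d-1}\cdot Y\geq\theta H^d\cdot Y$ for all $d$-dimensional subvarieties $Y\subset\PP(E)$, and
$$
t\leq(1-\e)b\theta,\qquad q<\frac{\e m}7-2d-2e .
$$
\end{itemize}
\end{Theorem}

\demo
Let $T_0$ be the fiber product over $Z$ of $b$ copies of $\PP(E)$. Set $T=T_0\times_ZW$, a smooth variety of dimension $m+e$, and let $L=\O(1,\dots,1)\otimes\O(-t)$. We write $D$ also for its pull-back to $T$.

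The sheaf $\Omega_T^e(\log D)$ is filtered by the sheaves $\Omega^i_W(\log D)\otimes\Omega_{T/W}^{e-i}$. The direct images on $W$ of $\Omega_{T/W}^{p}\otimes L^{-1}$ all vanish for $p<e$. For $p=e$ the only nonzero one is $(E^*)^{\otimes b}(t)$, in degree $e$. Hence
$$
H^q(W,(E^*)^{\otimes b}(t))\cong H^{q+e}(T,\Omega_T^e(\log D)\otimes L^{-1}).
$$

We remove the logarithmic poles as in \cite{AMPW}. Let $\Delta$ be a positive rational multiple of $D$ with coefficients less than $1$. By Kawamata's covering lemma (\cite[Theorem 1-1-1]{KMM}) there is a finite Galois cover $\tau:T'\to T$ such that $T'$ is smooth and $\tau^*\Delta$ is integral. In suitable local coordinates $\tau$ extracts roots of some of the coordinates, including those that define $D$. Put $L'=\tau^*L\otimes\O(-\tau^*\Delta)$. In these coordinates one sees that the invariant part of $\tau_*(\Omega^e_{T'}\otimes L'^{-1})$ is $\Omega_T^e(\log D)\otimes L^{-1}$. So it suffices to prove, for one choice of $\Delta$, that
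\begin{equation}\label{goal}
H^{q+e}(T',\Omega^e_{T'}\otimes L'^{-1})=0 .
\end{equation}

In case a) the line bundle $L$ is ample on $T_0$. Thus $L'$ is ample for small $\Delta$, and (\ref{goal}) is the Akizuki--Nakano theorem.

In case b) set
$$
B_0=(2-\e)b\theta H,\qquad A_0=c_1(L)+B_0 .
$$
The class $A_0$ is the sum of the $b$ tautological classes and a multiple of $H$ with coefficient at least $b\theta$. Hence $A_0$ is ample on $T_0$, and $2A_0-B_0$ is nef. By the projection formula, $A_0B_0^{d-1}\geq(1+\e/2)B_0^d$ on every effective $d$-cycle of $T$. Define $\kappa\in(0,1/9]$ by $(1-\kappa)(1+\e/2)=1+\e/3$, and put $A_1=(1-\kappa)A_0$.

Let $Y$ be an effective $p$-cycle on $T$ and set $x_i=A_1^iB_0^{p-i}\cdot Y$. Then $x_{i+1}\geq(1+\e/3)x_i$ for $i\leq p-d$. Also $x_{i+1}\geq x_i/3$ for all $i<p$, because $3A_1-B_0$ is nef. Therefore $x_i\leq4^d(1+\e/3)^{i-p}x_p$, and
\begin{equation}\label{binom}
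(A_1+B_0)^p\cdot Y\leq4^d\lambda^pA_1^p\cdot Y,\qquad\text{where }\ \lambda=1+\frac1{1+\e/3}\geq\frac74 .
\end{equation}

Choose a rational $\kappa'>0$ so small that $\Gamma=A_0-\kappa'D$ is ample on $T$ and $\Delta=\kappa\kappa'D$ has coefficients less than $1$. The classes
$$
A=A_1+2\kappa\Gamma,\qquad B=B_0+\kappa\Gamma
$$
are ample on $T$, and $A-B=c_1(L)-\Delta$. Expand $(A+B)^p=\big((A_1+B_0)+3\kappa\Gamma\big)^p$ and apply (\ref{binom}) to the cycles $\Gamma^i\cdot Y$. Since $3\leq2\lambda$, we get
$$
(A+B)^p\cdot Y\leq4^d\lambda^pA^p\cdot Y .
$$
This inequality persists on the finite cover $T'$. So Proposition~\ref{AN} applies to $L'$ with $K=5^d\lambda^{m+e}$. Finally,
$$
(m+e)\big(2K^{-1/(m+e)}-1\big)\geq(m+e)\Big(\frac2\lambda-1\Big)-\frac2\lambda\,d\log5\geq\frac{\e m}7-2d ,
$$
and (\ref{goal}) follows.
\Box

\section{Factoring Out Equations}

From now on $X\subset\PP^n$ is a smooth variety of codimension $g\geq1$ and dimension $k>g(g+1)$. We write $I\subset R=\CC[x_0,\dots,x_n]$ for its homogeneous ideal and $V$ for its conormal bundle. The bundle $V^*(-1)$ is globally generated. Hence Theorem~\ref{van}a) gives, for every admissible resolution $W$ of a subvariety of $X$,
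\begin{equation}\label{LP}
H^q(W,V^{\otimes b}(t))=0\qquad\text{for }\ b\geq1,\quad t\leq0,\quad q<\dim W-b(g-1).
\end{equation}

Call forms $f_1,\dots,f_j\in I$ of degrees $\delta_1,\dots,\delta_j$ {\it independent\/} if they embed $U=\bigoplus\O_X(-\delta_i)$ as a subbundle of $V$. In this case the scheme $Y$ that they define is smooth of codimension $j$ along $X$. Each component of $Y$ has dimension at least $n-j\geq g$, and so meets $X$. It follows that $f_1,\dots,f_j$ is a regular sequence. If $j=g$ it follows that $Y=X$, and then $I=(f_1,\dots,f_g)$.

Fix independent forms with $0\leq j<g$, and set
$$
R_l=R/(f_1,\dots,f_l),\qquad J=IR_j,\qquad M=V/U,\qquad r=g-j .
$$
Thus $M$ is the conormal bundle of $X$ in $Y$, and it has rank $r$. Let $F$ be the minimal graded free resolution of $J$ over $R$, and let $P=F\otimes\O_X$ be the associated complex of sums of line bundles on $X$. The map from $\Tor_i(\O_Y,\O_X)=\bigwedge^iU$ to $\Tor_i(\O_X,\O_X)=\bigwedge^iV$ is injective. Consequently
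\begin{equation}\label{homology}
H_i(P)=\textstyle\bigwedge^{i+1}V\big/\bigwedge^{i+1}U\qquad(i\geq0).
\end{equation}
In particular $H_0(P)=M$. These sheaves are locally free, so (\ref{homology}) remains true after pull-back to $W$.

We wish to transfer vanishing statements from $P$ to $M$. The terms $M\otimes\bigwedge^iU$ in (\ref{homology}) stand in the way, and the next proposition disposes of them.

\begin{Proposition}\label{peel}
Let $W$ be a smooth projective variety mapping to $X$, let $G$ be a vector bundle on $W$, and let $q_0,t_0$ be integers. Suppose that for all $q\leq q_0$ and $t\leq t_0$,
$$
H^q(W,G\otimes P(t))=0\quad\text{and}\quad H^q(W,G\otimes M^{\otimes a}(t))=0\ \text{ for }2\leq a\leq g+1 .
$$
Then $H^q(W,G\otimes M(t))=0$ for $q\leq q_0-2g^3$ and $t\leq t_0$.
\end{Proposition}

The proof uses Eisenbud's operators (\cite[Section 1]{E}). Let $C$ be a complex of graded free $R_j$-modules that is zero in sufficiently low homological degree. Lift its differential to a map $\tilde\partial$ over $R$, and write $\tilde\partial^2=\sum f_l\tilde\chi_l$. The induced maps $\chi_l:C\to C(-\delta_l)[2]$ are chain maps, and they are natural in $C$ up to homotopy. We regard them as natural transformations on the derived category.

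For a graded $R_j$-module $Q$ put $K_l(Q)=Q\otimes^{\bf L}_{R_l}R_j$. Its $i$-th homology is $Q\otimes\bigwedge^i\big(\bigoplus_{l'>l}R_j(-\delta_{l'})\big)$. With a suitable choice of sign for the $\chi_l$, there are exact triangles
\begin{equation}\label{gysin}
K_{l-1}(Q)\longrightarrow K_l(Q)\stackrel{\chi_l}{\longrightarrow}K_l(Q)(-\delta_l)[2].
\end{equation}
To see this, lift a free resolution $C$ of $Q$ over $R_l$ to $R_{l-1}$, with $\tilde\partial^2=f_l\tilde\chi$. Then $\tilde C\oplus\tilde C(-\delta_l)[1]$, with differential
$\left(\begin{smallmatrix}\tilde\partial&f_l\\-\tilde\chi&-\tilde\partial\end{smallmatrix}\right)$,
resolves $Q$ over $R_{l-1}$. Tensoring with $R_j$ gives (\ref{gysin}). We may also apply this with any one of the forms listed last. Doing so shows that the connecting map
$$
Q\longrightarrow\textstyle\bigoplus_lQ(-\delta_l)[2]
$$
of the homological truncation $\tau_{\leq1}K_0(Q)$ has components $\chi_1,\dots,\chi_j$.

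Write $C_X$ for the derived restriction to $X$ of the complex of sheaves on $Y$ defined by $C$. Then $K_0(J)_X=P$, while $J_X$ has homology $H_i(J_X)=\bigwedge^{i+1}M$ for $i\geq0$. Let $\pi:J_X\to M$ be the map to $H_0$. We view $f_l$ as a map $\O_X(-\delta_l)\to V$.

\begin{Lemma}\label{CH}
There is a class $\alpha\in\Ext^2_X(M,M\otimes V)$ such that
$$
\alpha\circ\pi=\sum_lf_l\cdot(\pi\circ\chi_l)
$$
as maps $J_X\to M\otimes V[2]$. Its $r$-th power in $\Ext^{2r}_X(M,M\otimes\Sym^rV)$ is zero.
\end{Lemma}

\noindent{\bf Proof of Lemma~\ref{CH}.}
Let $Q=J/J^2$, whose sheaf is $M$. The map $\pi$ factors through $Q_X$, so by naturality it suffices to prove the formula with $Q_X\to M$ in place of $\pi$.

The complex $K_0(Q)_X=M\otimes^{\bf L}_{\O_{\PP^n}}\O_X$ has $H_0=M$ and $H_1=M\otimes V$. Let $\alpha$ be the connecting map of its truncation $\tau_{\leq1}$. (This class is studied in \cite{AC}.) Restriction to $X$ is right exact, so $K_0(Q)_X\to(\tau_{\leq1}K_0(Q))_X$ is an isomorphism on $H_0$ and $H_1$. We obtain a morphism of triangles
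$$
\begin{array}{ccccccc}
Q_X\otimes U[1]&\longrightarrow&(\tau_{\leq1}K_0(Q))_X&\longrightarrow&Q_X&\stackrel{(\chi_l)}{\longrightarrow}&Q_X\otimes U[2]\\[2pt]
\downarrow&&\downarrow&&\downarrow&&\downarrow\\[2pt]
M\otimes V[1]&\longrightarrow&\tau_{\leq1}(K_0(Q)_X)&\longrightarrow&M&\stackrel{\alpha}{\longrightarrow}&M\otimes V[2].
\end{array}
$$
The first and third vertical maps are determined by their effect on the lowest homology. There they are the inclusion $M\otimes U\to M\otimes V$ and the identity of $M$. The last square is the required formula.

Now represent $\alpha$ by a $\bar\partial$-closed $(0,2)$-form with values in ${\mathcal End}(M)\otimes V$. Locally this is an $r\times r$ matrix over the commutative ring of forms $\bigoplus_i{\mathcal A}^{0,2i}(\Sym^iV)$. The coefficients of its characteristic polynomial are globally defined closed forms. Their classes lie in the groups $H^{2i}(X,\Sym^iV)$, $1\leq i\leq r$, which vanish by (\ref{LP}). By the Cayley--Hamilton theorem, $\alpha^r$ is exact.
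\Box

\medskip

\noindent{\bf Proof of Proposition~\ref{peel}.}
All twists in this proof are at most $t_0$. Set
$$
h_l^q(t)=H^q\big(W,G\otimes K_l(J)_X(t)\big).
$$
The higher homology sheaves $\bigwedge^{i+1}M$ of $J_X$ are summands of $M^{\otimes(i+1)}$. So the hypothesis implies that
\begin{equation}\label{iso}
\pi:h_j^q(t)\longrightarrow H^q(W,G\otimes M(t))\quad\text{is bijective for }q\leq q_0-g .
\end{equation}

We claim that $\chi_l^r$ annihilates $h_j^q(t)$ for $q\leq q_0-3g$. Let $y$ be an element of this group. Applying Lemma~\ref{CH} $r$ times gives
$$
0=\alpha^r\pi(y)=\sum_{l_1,\dots,l_r}f_{l_1}\cdots f_{l_r}\,\pi(\chi_{l_1}\cdots\chi_{l_r}y)
$$
in $H^{q+2r}(W,G\otimes M\otimes\Sym^rV(t))$. The quotient $\Sym^rV/\Sym^rU$ is filtered by the bundles $\Sym^aM\otimes\Sym^{r-a}U$ with $1\leq a\leq r$. By hypothesis, therefore, the map
$$
H^{q+2r}(W,G\otimes M\otimes\Sym^rU(t))\longrightarrow H^{q+2r}(W,G\otimes M\otimes\Sym^rV(t))
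$$
is injective. The displayed sum thus already vanishes with $U$ in place of $V$. Its component at $f_l^r$ is $\pi(\chi_l^ry)$, and the claim follows from (\ref{iso}).

Next consider the truncations $\tau_{\geq i}K_l(J)$, on which $\chi_l$ acts compatibly. The homology of $K_l(J)$ lies in degrees $0,\dots,g-1$ and consists of sums of nonpositive twists of $J$. By the claim, $\chi_l^r$ takes a class of degree $q'$ that comes from $\tau_{\geq i}$ to a class that comes from $\tau_{\geq i+1}$, provided $q'+i\leq q_0-3g$. Repeating this $g$ times, we see that
\begin{equation}\label{nil}
\chi_l^{rg}\ \text{ annihilates }h_l^q(t)\text{ for }q\leq q_0-4g^2 .
\end{equation}

We now show by induction on $l$ that $h_l^q(t)=0$ for $q\leq q_0-2g^2(l+1)$. For $l=0$ this is part of the hypothesis. Let $l\geq1$. By (\ref{gysin}), the map $\chi_l$ is injective on $h_l^q(t)$ whenever $h_{l-1}^q(t)=0$. Hence $\chi_l^{rg}$ is injective in the stated range, and (\ref{nil}) completes the induction. Since $j+1\leq g$, the case $l=j$ together with (\ref{iso}) proves the proposition.
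\Box

\section{Complete Intersections}

We can now prove the main result.

\begin{Theorem}\label{main}
Let $X\subset\PP^n_\CC$ be a smooth variety of codimension $g\geq 1$, with homogeneous coordinate ring $R/I$. If
$$
\dim X\geq10^4g^6\qquad\text{and}\qquad\depth R/I\geq16g^4,
$$
then $I$ is generated by $g$ forms.
\end{Theorem}

\demo
By the theorems of Barth and Larsen (see \cite[Section 3.2]{L}), the Picard group of $X$ is generated by $\O_X(1)$, and $H^{2i}(X,\QQ)=\QQ H^i$ for $i\leq g$.

It suffices to find $g$ independent forms in $I$, and we do so one at a time. Suppose that $0\leq j<g$ and that $f_1,\dots,f_j$ are independent, where each $f_i$ has least degree among the forms of $I$ outside $(f_1,\dots,f_{i-1})$. Use the notation of Section 4 and put $\delta_0=1$, so that $\delta_0\leq\delta_1\leq\dots\leq\delta_j$. As part of the induction we assume that
\begin{equation}\label{ind}
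H^0(X,M^{\otimes b}(t))=0\qquad\text{for }1\leq b\leq g\text{ and }t<\delta_j .
\end{equation}
For $j=0$ this follows from (\ref{LP}).

Let $\delta$ be the least degree of a nonzero element of $J$. The module $F_i$ is generated in degrees at least $\delta+i$. The sequence $0\to J\to R_j\to R/I\to0$ shows that $\depth J>\depth R/I$. Therefore
\begin{equation}\label{length}
F_i=0\qquad\text{for }i>n-16g^4 .
\end{equation}
This is our only use of the hypothesis on depth. In what follows, $W$ denotes any admissible resolution of a subvariety of $X$ of codimension at most $g$, so that $\dim W\geq n-2g$. The case $W=X$ is included.

\medskip
\noindent{\it Step 1: Nonpositive twists.}
The bundle $M^{\otimes b}$ is resolved by the $b$-th tensor power of the complex $U\to V$. By (\ref{LP}) and the Kawamata--Viehweg theorem,
\begin{equation}\label{neg}
H^q(W,M^{\otimes b}(t))=0\qquad\text{for }q<\dim W-bg,
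\end{equation}
provided that $b\geq1$ and $t\leq0$, or that $b=0$ and $t<0$.

\medskip
\noindent{\it Step 2: High tensor powers.}
Let $\rho$ be the rank of the maximal destabilizing subsheaf of $M$. The determinant of this subsheaf is $\O_X(-u)$ for some integer $u$, and it gives
\begin{equation}\label{section}
H^0(X,M^{\otimes\rho}(u))\neq0 .
\end{equation}
By (\ref{ind}) we have $u\geq\delta_j\geq1$. The least slope of $M^*$ is $\mu=u/\rho$.

Set $\sigma=gu$, so that $\delta_1+\dots+\delta_j\leq\sigma\leq g^2\mu$. The globally generated bundle $\bigwedge^{j+1}V^*$ maps onto $M^*(\delta_1+\dots+\delta_j)$. Hence $E=M^*(\sigma)$ is nef. Its least slope is $\sigma+\mu$, and its Chern classes are rational multiples of powers of $H$. Since
$$
\Big(1-\frac1{4g^2}\Big)(\sigma+\mu)\geq\sigma+\frac\mu2,
$$
Theorem~\ref{slope} shows that $E$ satisfies the slope hypothesis of Theorem~\ref{van}b), with $d=101g^4$ and $\theta=\sigma+\mu/2$. The same is then true of its restriction to any subvariety. Take $\e=1/(6g^2)$.

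Let $4g\leq b\leq5g$ and $t\leq u$. Then $M^{\otimes b}(t)=(E^*)^{\otimes b}(t+b\sigma)$, and
$$
t+b\sigma\leq b(\sigma+\mu/4)\leq(1-\e)b\theta .
$$
Furthermore,
$$
\frac{\e\dim W}7-2d-2b(r-1)\geq238g^4-202g^4-10g^2>9g^4 .
$$
We conclude that
\begin{equation}\label{high}
H^q(W,M^{\otimes b}(t))=0\qquad\text{for }4g\leq b\leq5g,\quad t\leq u,\quad q\leq9g^4 .
\end{equation}

\medskip
\noindent{\it Step 3: Low tensor powers.}
Put $t_1=\min\{u,\delta-1\}$, and $t_b=\min\{u,\delta\}$ for $b\geq2$. Let $1\leq b<4g$. By (\ref{length}) and (\ref{neg}),
$$
H^q(W,M^{\otimes(b-1)}\otimes P(t))=0\qquad\text{for }t\leq t_b\text{ and }q\leq9g^4 .
$$
Indeed, the terms of $P(t)$ are sums of line bundles of nonpositive degree, and of negative degree if $b=1$. The cohomological degrees involved are at most
$$
9g^4+n-16g^4<n-2g-4g^2 .
$$

Starting from (\ref{high}), apply Proposition~\ref{peel} with $G=M^{\otimes(b-1)}$ and $t_0=t_b$, for $b=4g-1,\dots,1$ in turn. Each application uses the vanishing already proved for the powers $b+1,\dots,b+g$, and it lowers the range of $q$ by $2g^3$. As $9g^4-4g\cdot2g^3\geq g$, we arrive at
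\begin{equation}\label{low}
H^q(W,M^{\otimes b}(t))=0\qquad\text{for }1\leq b\leq5g,\quad t\leq t_b,\quad q\leq g .
\end{equation}
If $\delta>u$, then $t_b=u$ for all $b$, and (\ref{low}) contradicts (\ref{section}). Thus $\delta\leq u$. Hence $t_1=\delta-1$, and $t_b=\delta$ for $b\geq2$.

\medskip
\noindent{\it Step 4: The next equation.}
Let $f\in I$ be a form of degree $\delta$ whose image in $J$ is nonzero. We claim that the section of $M(\delta)$ defined by $f$ vanishes nowhere. Suppose otherwise. By Krull's principal ideal theorem, its zero locus has a component of codimension at most $r\leq g$. Let $W$ be an admissible resolution of this component.

As a minimal generator of $J$, the form $f$ gives a nonzero section of $P_0(\delta)$ on $W$. For $i\geq1$ the bundle $P_i(\delta)$ is a sum of line bundles of negative degree. So $H^{i-1}(W,P_i(\delta))=0$, by (\ref{length}) and (\ref{neg}). It follows that the class of $f$ in $H^0(W,P(\delta))$ is nonzero.

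On the other hand, this class maps to zero in $H^0(W,M(\delta))$, by the choice of $W$. Hence $H^i(W,H_i(P)(\delta))\neq0$ for some $i$ with $1\leq i<g$. By (\ref{homology}), the bundle $H_i(P)(\delta)$ is filtered by the bundles
$$
\textstyle\bigwedge^cM\otimes\bigwedge^{i+1-c}U\otimes\O(\delta),\qquad c\geq1 .
$$
For $c\geq2$ these are sums of summands of bundles $M^{\otimes c}(t)$ with $t\leq\delta$. For $c=1$ they are sums of bundles $M(t)$ with $t<\delta$, because $i\geq1$. In both cases $H^i$ vanishes by (\ref{low}). This contradiction proves the claim.

Thus $f_1,\dots,f_j$ and $f_{j+1}=f$ are independent. It remains to verify (\ref{ind}) for the new quotient $M'=M/\O_X(-\delta)$. The bundle $M'^{\otimes b}(t)$ has a resolution whose $i$-th term is a sum of copies of $M^{\otimes(b-i)}(t-i\delta)$. Let $b\leq g$ and $t<\delta$. The $i$-th cohomology of this term on $X$ vanishes by (\ref{low}) if $i<b$, and by (\ref{neg}) if $i=b$. So $H^0(X,M'^{\otimes b}(t))=0$, and the induction is complete.
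\Box

\medskip

An arithmetically Cohen--Macaulay variety has $\depth R/I=\dim X+1$, so we obtain:

\begin{Corollary}\label{acm}
A smooth arithmetically Cohen--Macaulay variety in $\PP^n_\CC$ of codimension $g$ and dimension at least $10^4g^6$ is a complete intersection.
\end{Corollary}

Finally, we restate this as a height estimate, in the form in which Hartshorne's conjecture appears in \cite{EHU2}. In contrast to the bound of Faltings and Huneke, the number of generators does not enter.

\begin{Corollary}
Let $I\subset R=\CC[x_0,\dots,x_n]$ be a homogeneous ideal of height $g$ such that $R/I$ is Cohen--Macaulay. If $I$ is not a complete intersection, then the singular locus of $R/I$ has codimension at most $10^4g^6+1$ in ${\rm Spec}(R/I)$.
\end{Corollary}

\demo
Set $k=10^4g^6$ and suppose that the codimension is at least $k+2$. The singular locus contains the vertex, so $\dim R/I\geq k+2$. Factor out general linear forms until the dimension is $k+1$. The resulting ring is Cohen--Macaulay, and by Bertini's theorem it is regular away from the vertex. It is therefore the coordinate ring of a smooth connected variety of dimension $k$ and codimension $g$. By Corollary~\ref{acm} its ideal is generated by $g$ forms. The linear forms are a regular sequence on $R/I$, so $I$ is generated by $g$ forms as well, a contradiction.
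\Box

\end{document}
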